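\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\dx}{\,\mathrm dx}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Courant's nodal domain theorem for elliptic operators with rough coefficients: Lebesgue points and sharp bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
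\maketitle

{\bfseries Abstract.}
We answer Alessandrini's question for which coefficients of a uniformly elliptic operator in dimension $d\ge3$ Courant's nodal domain theorem is valid.
Our tool is a blow-up at Lebesgue points of the coefficient, as used for topological derivatives.
If quasi every point is a Lebesgue point, then Courant's theorem holds for all potentials and densities if and only if there are no two nonzero solutions whose product vanishes.
For such coefficients, a $k$-th eigenfunction, $k\ge2$, has at most $2(k-1)$ nodal domains.
This number is attained by coefficients that are H\"older continuous of every order less than one.
For bounded measurable coefficients there is no bound in terms of $k$: a second eigenfunction can have arbitrarily many nodal domains.

\bigskip

{\bfseries Keywords. } Nodal domains, Courant's theorem, measurable coefficients, Lebesgue points, unique continuation

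\bigskip

{\bfseries MSC (2020) classification. } 35B05, 35P05, 35J15, 35B60

\section{Introduction}

This article is concerned with the eigenvalue problem
\begin{equation}\label{eq_evp}
 -\dv(a\nabla y)+qy=\lambda\rho y \ \text{ in }\Omega,\qquad y\in H^1_0(\Omega),
\end{equation}
on a bounded domain $\Omega\subset\R^d$.
The matrix function $a$ is bounded, symmetric, and uniformly positive definite, the potential $q$ is bounded, and the density $\rho$ lies between two positive constants.
The nodal domains of $y$ are the connected components of $\{y\ne0\}$, and $\cN(y)$ denotes their number.
For smooth data, Courant's theorem \cite{Courant} states that every eigenfunction to the $k$-th eigenvalue satisfies
\begin{equation}\label{eq_courant}
 \cN(y)\le k .
\end{equation}

The classical proof ends with an appeal to unique continuation.
This is available for Lipschitz continuous $a$ \cite{AKS}, but for $d\ge3$ it can fail for H\"older continuous $a$ \cite{Plis,Miller,Mandache,Filonov}.
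Alessandrini \cite{Ale98} proved \eqref{eq_courant} for measurable coefficients in the plane.
For $d\ge3$ and H\"older continuous $a$, he obtained
\begin{equation}\label{eq_ale}
 \cN(y)\le 2(k-1),\qquad k\ge2.
\end{equation}
In \cite[Problem 6.1]{Ale20}, he asked under which conditions on $a$, not implying unique continuation, Courant's theorem remains valid.
A bound involving the multiplicity of the eigenvalue holds in great generality \cite{KellerSchwarz}.
Recently, \eqref{eq_courant} was proved for H\"older coefficients and generic potentials \cite{ChatzakouHelffer},
and the bound $k+1$ was obtained in a setting where unique continuation holds on two subdomains \cite[Section 8]{FrankHelffer}.
To our knowledge, no uniformly elliptic operator violating \eqref{eq_courant} has appeared in the literature.

We approach the question with an idea from optimal control.
Wachsmuth \cite{Wachsmuth} showed that topological derivatives can be computed without any continuity of $a$.
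If $x_0$ is a Lebesgue point, then $a(x_0+r\,\cdot)$ converges strongly in $L^2_{\mathrm{loc}}$ to a constant matrix.
Weak convergence of the rescaled gradients is therefore enough to arrive at an equation with constant coefficients.
We apply this at points of the nodal set, where the limit equation supplies the unique continuation that \eqref{eq_evp} lacks.
The outcome is expressed by the following number.

\begin{definition}
Let $\cS(a)$ be the set of all $y\in H^1_0(\Omega)\setminus\{0\}$ such that $\dv(a\nabla y)=qy$ for some $q\in L^\infty(\Omega)$.
We denote by $\ell(a)\in\{1,2,\dots,\infty\}$ the supremum of all $\ell$ for which there are $y_1,\dots,y_\ell\in\cS(a)$ with $y_iy_j=0$ for $i\ne j$.
\end{definition}

For $d\ge3$, we prove the following.
\begin{enumerate}
\item Suppose that all points outside a set of capacity zero are Lebesgue points of $a$. This covers continuous coefficients and coefficients in $H^1$. Then \eqref{eq_ale} holds, and
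\[
 \sup\,(\cN(y)-k)=\ell(a)-1,
\]
where the supremum runs over all $q$, $\rho$, $k$, and all $k$-th eigenfunctions (Theorem \ref{thm_char}).
Thus $\ell(a)=1$ is necessary and sufficient for Courant's theorem. This condition does not imply unique continuation (Corollary \ref{cor_noucp}).
A less explicit criterion holds for all measurable $a$ (Theorem \ref{thm_converse}).
\item For every $k\ge2$, equality in \eqref{eq_ale} occurs for a coefficient that is H\"older continuous of every order $\beta<1$ (Theorem \ref{thm_hoelder}).
So Courant's theorem fails in every H\"older class below Lipschitz.
\item For every $m\ge3$, there is a bounded measurable coefficient with a second eigenfunction that has $m$ nodal domains (Theorem \ref{thm_wada}).
So \eqref{eq_ale} is false without the assumption on Lebesgue points.
\end{enumerate}
Both families of examples exist on every smooth bounded domain, with $q=0$ and $\rho=1$.

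Several other ideas are borrowed.
The way three phases are excluded in the blow-up limit follows the proof by Tolsa and Volberg \cite{TolsaVolberg} of a theorem of Tsirelson \cite{Tsirelson} on harmonic measure.
Two-phase blow-ups with discontinuous coefficients are studied in \cite{AzzamMourgoglou,GoeringSkorobogatova}.
Lemma \ref{lem_torus} is a variant of the constructions in \cite{Plis,Miller,Mandache,Filonov}; we prove it because we need to count its nodal domains.
In the last example we choose the solution first and the coefficient afterwards, as in \cite{DavidMayboroda}.
Its geometry is that of the lakes of Wada, and related configurations occur in the theory of quasiregular maps \cite{Rickman,EremenkoLewis,DrasinPankka}.

Section \ref{sec_count} reduces the nodal count to the number of linear relations between certain measures.
These relations are determined by blow-up in Section \ref{sec_blowup}.
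The examples are constructed in Sections \ref{sec_hoelder} and \ref{sec_wada}.

\paragraph{Notation}
We write $B(x,r)$ for open balls, $\chi_E$ for characteristic functions, and $\cH_\Sigma$ for the surface measure of a hypersurface $\Sigma$.
Distances in the maximum norm are denoted by $\dist_\infty$, and capacity means $H^1$-capacity.
The letters $c,C$ stand for positive constants that may change from line to line.

\section{Counting nodal domains for general coefficients}\label{sec_count}

\subsection{Setup of the problem}

The following assumption is in force in the whole article.

\begin{assumption}
The set $\Omega\subset\R^d$ is a bounded domain, and $d\ge3$.
Potentials $q$ and densities $\rho$ belong to $L^\infty(\Omega)$, and $\operatorname{ess\,inf}\rho>0$.
Coefficients belong to
\[
 \cA:=\{a\in L^\infty(\Omega;\R^{d,d}):\ a=a^T,\ a\ge\alpha I \text{ a.e.\ for some }\alpha>0\}.
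\]
\end{assumption}

Given $a\in\cA$, we abbreviate
\[
 Lv:=\dv(a\nabla v),\qquad E_q(v):=\int_\Omega a\nabla v\cdot\nabla v+qv^2\dx .
\]
The eigenvalues $\lambda_1<\lambda_2\le\dots$ of \eqref{eq_evp} are repeated according to multiplicity, and a $k$-th eigenfunction is any eigenfunction to $\lambda_k$.
We use the standard properties of weak solutions from \cite[Chapter 8]{GT}: the maximum principle, boundedness of subsolutions, H\"older estimates, and Harnack's inequality.
In particular, elements of $\cS(a)$ are continuous in $\Omega$.

\subsection{Nodal measures}

\begin{lemma}\label{lem_nodal}
Let $y\in\cS(a)$ with $Ly=qy$. Then $y$ has finitely many nodal domains $D_1,\dots,D_m$.
The functions $u_i:=|y|\chi_{D_i}$ belong to $H^1_0(\Omega)$, and $E_q$ vanishes on their span.
The distributions
\begin{equation}\label{eq_mu}
 \mu_i:=Lu_i-qu_i
\end{equation}
are nonnegative Radon measures on $\Omega$, which are concentrated on $\{y=0\}$ and vanish on sets of capacity zero.
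If $m\ge2$, then $\mu_i\ne0$ for all $i$.
\end{lemma}
\begin{proof}
Near each point of $\Omega$, the function $(u_i-\epsilon)^+$ coincides with $(|y|-\epsilon)^+$ or with zero.
Letting $\epsilon\searrow0$ gives $u_i\in H^1(\Omega)$ and $\nabla u_i=\chi_{D_i}\nabla|y|$.
Since $0\le u_i\le|y|$, we have $u_i\in H^1_0(\Omega)$.
Testing the equation with $u_i$ yields $E_q(u_i)=0$.
Hence $E_q$ vanishes on the span, whose dimension is thus at most the number of nonpositive eigenvalues of $-L+q$.

Let $0\le\varphi\in C_c^\infty(\Omega)$. Testing with $\varphi\min(u_i/\epsilon,1)$ shows
\[
 \langle\mu_i,\varphi\rangle=\lim_{\epsilon\searrow0}\frac1\epsilon\int_{\{u_i<\epsilon\}}\varphi\, a\nabla u_i\cdot\nabla u_i\dx\ge0 .
\]
So $\mu_i$ is a nonnegative measure in $H^{-1}(\Omega)$, and such measures vanish on sets of capacity zero.
By definition, $\mu_i$ is zero on every $D_j$.
If $\mu_i=0$, then $u_i>0$ in $\Omega$ by Harnack's inequality, and $m=1$.
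\end{proof}

We call $\mu_1,\dots,\mu_m$ the nodal measures of $y$ and define
\[
 W(y):=\Big\{c\in\R^m:\ \sum_{i=1}^m c_i\mu_i=0\Big\},\qquad w(y):=\dim W(y).
\]
Thus $c\in W(y)$ means that $\sum c_iu_i$ solves the same equation as $y$.
If $s_i$ is the sign of $y$ on $D_i$, then $(s_1,\dots,s_m)\in W(y)$.
Courant's argument gives the next estimate.

\begin{lemma}\label{lem_upper}
Every $k$-th eigenfunction $y$ of \eqref{eq_evp} satisfies $\cN(y)\le k-1+w(y)$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem_nodal} with the potential $q-\lambda_k\rho$.
All nonzero combinations of the $u_i$ have Rayleigh quotient $\lambda_k$.
Those that are orthogonal in $L^2(\rho\dx)$ to the first $k-1$ elements of an orthonormal eigenbasis are therefore eigenfunctions to $\lambda_k$.
Hence $w(y)\ge m-(k-1)$.
\end{proof}

\subsection{Perturbation of the potential}

We will show that Lemma \ref{lem_upper} becomes an equality after a change of $q$.
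To preserve the nodal measures, we add functions with compact support to the $u_i$.
Smooth cut-off functions are not suitable, since $L$ need not map them to bounded functions.

\begin{lemma}\label{lem_bump}
Let $B\Subset D'\Subset D\subset\Omega$, where $B$ is a ball and $D',D$ are domains.
Let $\Lambda$ be the first Dirichlet eigenvalue of $-L$ on $B$, and let $n>0$.
Then there is a continuous function $0\le\phi\in H^1_0(\Omega)$ with compact support in $D$ such that $\phi>0$ in $D'$, $L\phi\in L^\infty(\Omega)$, and
\[
 L\phi\ge(n\chi_{\Omega\setminus B}-\Lambda\chi_B)\,\phi .
\]
\end{lemma}
\begin{proof}
Set $p:=n\chi_{\Omega\setminus B}$. Let $g\ge0$ minimize $E_p$ over $H^1_0(D')$ subject to $\int_Bg^2\dx=1$.
The minimum $\sigma$ lies in $(0,\Lambda]$. The function $g$ solves $Lg=pg-\sigma\chi_Bg$ in $D'$, where it is bounded and positive.
For $H>0$, let $\phi$ minimize the strictly convex functional
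\[
 \frac12E_p(\phi)+\frac23H\int_{\Omega\setminus D'}|\phi|^{3/2}\dx-\sigma\int_Bg\phi\dx
\]
over $H^1_0(\Omega)$. Then $\phi\ge0$ and
\[
 L\phi=p\phi+H\chi_{\Omega\setminus D'}\sqrt\phi-\sigma\chi_Bg .
\]
It follows that $\phi\le M$ with $M$ independent of $H$.
The maximum principle in $D'$ gives $\phi\ge g$. This proves all claims except the one on the support.

Fix $0<r<\dist(D',\partial D)$, extend $\phi$ by zero, and let $M_j$ be its supremum on $\{\dist(\cdot,D')\ge r(1-2^{-j})\}$.
Let $r_j:=2^{-j-1}r$ and $x\in\Omega$ with $\dist(x,D')\ge r-r_j$.
We test the equation with $\eta^2\phi$, where $\eta$ is a cut-off function for $B(x,r_j/2)$ in $B(x,r_j)$. This gives
\[
 H\int_{B(x,r_j/2)}\phi^{3/2}\dx\le Cr_j^{d-2}M_j^2 .
\]
Since $\phi$ is a subsolution outside $\overline{D'}$, the local bounds \cite[Theorems 8.17, 8.25]{GT} yield $\phi(x)^2\le Cr_j^{-d}\int_{B(x,r_j/2)}\phi^2\dx$.
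Hence $M_{j+1}^2\le CH^{-1}4^jM_j^{5/2}$, with $C$ independent of $H$ and $j$.
For large $H$, induction gives $M_j\le16^{-j}M$. So $\phi=0$ where $\dist(\cdot,D')\ge r$.
\end{proof}

\begin{theorem}\label{thm_converse}
Let $a\in\cA$, $y\in\cS(a)$, and $k:=\cN(y)-w(y)+1$.
Then there is a potential such that \eqref{eq_evp} with $\rho=1$ has a $k$-th eigenfunction with the same nodal domains as $y$.
Consequently, \eqref{eq_courant} holds for all $q$, $\rho$, and $k$ if and only if $w(y)=1$ for all $y\in\cS(a)$.
\end{theorem}
\begin{proof}
We use the notation of Lemma \ref{lem_nodal}.
Choose balls $B_i$ and domains $B_i\Subset D_i^0\Subset D_i^1\Subset\cdots$ that exhaust $D_i$.
Let $(\Lambda_i,e_i)$ be the first Dirichlet eigenpair of $-L$ on $B_i$.
For $n\ge1$, let $\phi_{i,n}$ be given by Lemma \ref{lem_bump} with $D'=D_i^n$.
After multiplying it by a large constant, we have
\[
 \vartheta_{i,n}:=\frac{u_i}{u_i+\phi_{i,n}}\le\frac1n\quad\text{on }D_i^{n-1}.
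\]
Define
\[
 q_n:=\frac{qu_i+L\phi_{i,n}}{u_i+\phi_{i,n}}\ \text{ on }D_i,\qquad q_n:=n\ \text{ on }\{y=0\}.
\]
Then $q_n\in L^\infty(\Omega)$, since $u_i$ has a positive lower bound on the support of $\phi_{i,n}$.
Moreover, $(L-q_n)(u_i+\phi_{i,n})=\mu_i$.
Hence $y_n:=\sum s_i(u_i+\phi_{i,n})$ is an eigenfunction of $-L+q_n$ to the eigenvalue zero, with nodal domains $D_1,\dots,D_m$.
This eigenvalue has multiplicity at least $w(y)$, and $\lambda_m\le0$ by Lemma \ref{lem_nodal} applied to $y_n$.
If $\lambda_{m+1}>0$ for some $n$, then $\lambda_k=\dots=\lambda_m=0$, which is the first claim.

Suppose that $\lambda_{m+1}\le0$ for all $n$.
Then there are $v_n\in H^1_0(\Omega)$ with $\|v_n\|_{L^2}=1$ and $E_{q_n}(v_n)\le0$, which are $L^2$-orthogonal to $e_1,\dots,e_m$.
On $D_i$ we have
\[
 q_n\ge\vartheta_{i,n}\,q+(1-\vartheta_{i,n})(n\chi_{\Omega\setminus B_i}-\Lambda_i\chi_{B_i}).
\]
So $q_n\ge-C$ in $\Omega$, $\liminf q_n\ge-\Lambda_i$ on $B_i$, and $q_n\to\infty$ a.e.\ outside the balls.
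A subsequence of $(v_n)$ converges to some $v$ weakly in $H^1_0(\Omega)$, strongly in $L^2(\Omega)$, and a.e.
By Fatou's lemma, $v=0$ a.e.\ outside the balls, so that $v|_{B_i}\in H^1_0(B_i)$, and
\[
 \sum_{i=1}^m\int_{B_i}a\nabla v\cdot\nabla v-\Lambda_iv^2\dx\le0 .
\]
Since $\Lambda_i$ is simple and $v$ is orthogonal to $e_i$, we get $v=0$. This contradicts $\|v\|_{L^2}=1$.
The second claim follows from the first and Lemma \ref{lem_upper}.
\end{proof}

\subsection{Removing the potential}

In the examples, the potential will be absorbed into the coefficient.
We need the following result of Dacorogna and Moser \cite[Theorem 1]{DacorognaMoser}.
Let $\Omega$ be smooth, $j\ge0$, $0<\beta<1$, and let $f\in C^{j,\beta}(\overline\Omega)$ be positive with mean value one.
Then there is a $C^{j+1,\beta}$-diffeomorphism $\Psi$ of $\overline\Omega$ with $\det D\Psi=f$.

\begin{lemma}\label{lem_remove}
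Let $\Omega$ be smooth, and let $y$ be a $k$-th eigenfunction for the data $(a,q,1)$.
Then there are $\tilde a\in\cA$, a $C^1$-diffeomorphism $\Psi$ of $\overline\Omega$, and a $k$-th eigenfunction for the data $(\tilde a,0,1)$ whose nodal domains are the images of those of $y$ under $\Psi$.
If $a\in C^{0,\beta}(\overline\Omega)$ for all $\beta<1$, then the same can be achieved for $\tilde a$.
\end{lemma}
\begin{proof}
After adding a constant, we have $q\ge0$. Let $p$ solve $Lp=qp$ with $p=1$ on $\partial\Omega$.
Then $p$ is positive and H\"older continuous on $\overline\Omega$.
Testing with $pv^2$, $v\in C_c^\infty(\Omega)$, gives
\[
 \int_\Omega|\nabla p|^2v^2\dx\le C\|v\|_{H^1}^2,\qquad E_q(pv)=\int_\Omega p^2a\nabla v\cdot\nabla v\dx .
\]
So $v\mapsto pv$ is an isomorphism of $H^1_0(\Omega)$.
Choose $\Psi$ such that $\det D\Psi$ is a constant multiple of $p^2$, and set $\tilde a:=(D\Psi\,a\,D\Psi^T)\circ\Psi^{-1}$.
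The Rayleigh quotient of $p\,(v\circ\Psi)$ for $(a,q,1)$ equals that of $v$ for $(\tilde a,0,1)$, which proves the first claim.
In the H\"older case, $p\in C^{1,1/2}(\overline\Omega)$ by \cite[Theorem 8.34]{GT}, and we can take $\Psi$ of class $C^2$.
\end{proof}

\section{Blow-up at Lebesgue points}\label{sec_blowup}

\subsection{Transformed equations}

We call $x_0\in\Omega$ a Lebesgue point of $a$ if there is a matrix, denoted by $a(x_0)$, such that
\[
 \lim_{r\searrow0}r^{-d}\int_{B(x_0,r)}|a-a(x_0)|^2\dx=0 .
\]
As in \cite{Wachsmuth}, we use this in the form
\begin{equation}\label{eq_leb}
 a\circ T_r\to a(x_0)\ \text{ in }L^2_{\mathrm{loc}}(\R^d),\qquad T_r(x'):=x_0+rx'.
\end{equation}
Nodal measures are typically singular, so we need more Lebesgue points than the Lebesgue differentiation theorem provides.

\begin{assumption}\label{ass_leb}
All points of $\Omega$ outside a set of capacity zero are Lebesgue points of $a$.
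\end{assumption}

This holds if $a$ is continuous in $\Omega$, and also if $a\in\cA$ has entries in $H^1_{\mathrm{loc}}(\Omega)$, see \cite[Section 4.8]{EvansGariepy}.

\begin{lemma}\label{lem_two}
Let Assumption \ref{ass_leb} hold, and let $y\in\cS(a)$ have the nodal measures $\mu_1,\dots,\mu_m$.
Set $\mu:=\sum\mu_i$ and $f_i:=\mathrm d\mu_i/\mathrm d\mu$.
Then at $\mu$-almost every point at most two of the $f_i$ are positive.
\end{lemma}
\begin{proof}
By Lemma \ref{lem_nodal} and the differentiation theorems for Radon measures \cite[Sections 1.6, 1.7]{EvansGariepy}, $\mu$-almost every $x_0$ is a Lebesgue point of $a$ and satisfies $y(x_0)=0$ as well as
\begin{equation}\label{eq_typical}
 \liminf_{r\searrow0}\frac{\mu(B(x_0,r))}{r^d}>0,\qquad
 \lim_{r\searrow0}\frac1{\mu(B(x_0,r))}\int_{B(x_0,r)}|f_i-f_i(x_0)|\dd\mu=0
\end{equation}
for all $i$. Fix such a point, and let $h(r):=\sup_{B(x_0,r)}|y|$.
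Testing \eqref{eq_mu} with a cut-off function and using Caccioppoli's inequality for $y$, we find for small $r$
\begin{equation}\label{eq_mass}
 \mu(B(x_0,r))\le Cr^{d-2}h(2r).
\end{equation}
Hence $h(r)\ge cr^2$. It follows that $h(4r)\le32\,h(r)$ along a sequence $r\searrow0$, because otherwise $h(r)=O(r^{5/2})$.
Along this sequence, define
\[
 v_{i,r}:=\frac{u_i\circ T_r}{h(r)},\qquad \mu^r(E):=\frac{\mu(T_r(E))}{r^{d-2}h(r)} .
\]
Let $B:=B(0,2)$. For $\varphi\in C_c^\infty(B)$, equation \eqref{eq_mu} becomes
\begin{equation}\label{eq_transformed}
 \int_B(a\circ T_r)\nabla v_{i,r}\cdot\nabla\varphi+r^2(q\circ T_r)v_{i,r}\varphi\dx'=-\int_B\varphi\,(f_i\circ T_r)\dd\mu^r .
\end{equation}

The solutions $y\circ T_r/h(r)$ are bounded on $B(0,4)$, hence bounded in $H^1(B)$ and in a H\"older space on $\overline B$.
The $v_{i,r}$ inherit these bounds, since every segment that leaves $D_i$ meets $\{y=0\}$.
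The masses $\mu^r(B)$ are bounded by \eqref{eq_mass}.
For a subsequence, $v_{i,r}\to v_i$ uniformly and weakly in $H^1(B)$, and $\mu^r$ converges weakly-$*$ to a measure $\bar\mu$.
We have $v_i\ge0$, $v_i(0)=0$, and $v_iv_j=0$ for $i\ne j$. By the normalization, $v_l\not\equiv0$ for some $l$.
Due to \eqref{eq_leb} and \eqref{eq_typical}, we can pass to the limit in \eqref{eq_transformed}:
\[
 \dv(a(x_0)\nabla v_i)=f_i(x_0)\,\bar\mu\quad\text{in }B .
\]

Suppose that three of the numbers $f_i(x_0)$ are positive. Two of them have indices $i,j$ different from $l$.
The function $f_j(x_0)v_i-f_i(x_0)v_j$ solves a homogeneous elliptic equation with constant coefficients and vanishes on the open set $\{v_l>0\}$.
So it vanishes in $B$. As $v_iv_j=0$, this implies $v_i=0$, and hence $\bar\mu=0$.
Now $v_l$ is a nonnegative solution with $v_l(0)=0$. Therefore $v_l\equiv0$, a contradiction.
\end{proof}

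\subsection{Characterization of Courant's bound}

\begin{theorem}\label{thm_char}
Let $a\in\cA$ satisfy Assumption \ref{ass_leb}. Then every $k$-th eigenfunction of \eqref{eq_evp} with $k\ge2$ satisfies $\cN(y)\le2(k-1)$. Moreover,
\[
 \sup\,(\cN(y)-k)=\ell(a)-1,
\]
where the supremum is taken over all $q$, $\rho$, $k\ge1$, and all $k$-th eigenfunctions $y$.
In particular, Courant's theorem holds for all $q$ and $\rho$ if and only if there are no $y_1,y_2\in\cS(a)$ with $y_1y_2=0$.
\end{theorem}
\begin{proof}
Let $y\in\cS(a)$ have $m\ge2$ nodal domains.
We have $\sum f_i=1$ and $\sum s_if_i=0$ $\mu$-a.e.
By Lemma \ref{lem_two}, at $\mu$-almost every point exactly two densities $f_i,f_j$ are nonzero, and then $f_i=f_j=\frac12$ and $s_i=-s_j$.
Let us join $i\ne j$ by an edge if $\mu(\{f_i=f_j=\frac12\})>0$.
A vector $c$ belongs to $W(y)$ if and only if $c_i+c_j=0$ for all edges.
This says that $s_ic_i$ is constant on the connected components of the graph. So there are $w(y)$ components.

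No vertex is isolated, since $\mu_i\ne0$.
For each component $I$, the function $\sum_{i\in I}s_iu_i$ belongs to $\cS(a)$, and the product of two different such functions is zero. Hence
\begin{equation}\label{eq_w}
 w(y)\le\min(m/2,\ \ell(a)).
\end{equation}
For a $k$-th eigenfunction, Lemma \ref{lem_upper} now gives $m\le2(k-1)$ and $m-k\le\ell(a)-1$. The case $m=1$ is trivial.

Conversely, let $y_1,\dots,y_\ell\in\cS(a)$ have pairwise vanishing products, with $Ly_j=q_jy_j$.
All $y_j$ solve the equation with $q:=\sum q_j\chi_{\{y_j\ne0\}}$.
So $y:=\sum y_j$ belongs to $\cS(a)$, and $w(y)\ge\ell$.
Theorem \ref{thm_converse} provides a $k$-th eigenfunction with at least $k+\ell-1$ nodal domains.
\end{proof}

\section{H\"older continuous coefficients}\label{sec_hoelder}

\subsection{A compactly supported solution with two nodal domains}

\begin{lemma}\label{lem_torus}
Let $B\Subset\Omega$ be a ball. There is $a\in\cA$ with $a=I$ outside a compact subset of $B$ and $a\in C^{0,\beta}(\overline\Omega)$ for all $\beta<1$, such that some $y\in\cS(a)$ has compact support in $B$ and $\cN(y)=2$.
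\end{lemma}
\begin{proof}
We work with $(x,t)\in\T^{d-1}\times\R$, where $\T=\R/2\pi\mathbb Z$.
Fix a large integer $n_0$ and let $t_0:=-1/\log n_0$.
For $t_0\le t<0$ and $n\ge n_0$, set
\[
 s(t):=e^{-1/t},\qquad h_n(t):=\exp\Big(-\int_{t_0}^ts^3\dd t'-\sqrt n\,(s-n)^2\Big).
\]
Then $s$ runs through $[n_0,\infty)$, $s'=s\log^2s$, and $-h_n'/h_n=s^3+2\sqrt n\,(s-n)s\log^2s$.
Differentiating again, we get for $|s-n|\le1$
\[
 h_n''=n^6(1+e_n)h_n,\qquad |e_n|\le C/n,\qquad|e_n'|\le C\log^2n .
\]
Let $\zeta,\tilde\zeta:\R\to[0,1]$ be smooth.
We require that $\zeta=1$ on $[-\frac23,\frac23]$ and $\zeta=0$ outside $[-\frac34,\frac34]$, while $\tilde\zeta=1$ on $[-\frac34,\frac34]$ and $\tilde\zeta$ has support in $(-1,1)$.
Let $j(n):=1$ for odd $n$ and $j(n):=2$ for even $n$. Define
\[
 f_n:=\zeta(s-n)h_n,\qquad y:=\sum_{n\ge n_0}f_n(t)\cos(n^3x_{j(n)}).
\]
Let $a^0$ arise from $I$ by adding, for each $n$, the function $\tilde\zeta(s-n)e_n$ to the diagonal entry with index $j(n)$. Then
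\[
 \dv(a^0\nabla y)=\sum_{n\ge n_0}\epsilon_n(t)\cos(n^3x_{j(n)}),\qquad \epsilon_n:=f_n''-\zeta(s-n)h_n'' .
\]

The error $\epsilon_n$ is supported in $\frac23\le|s-n|\le\frac34$.
There, only one other mode $n'=n\pm1$ is present, and we have $f_{n'}=h_{n'}$, $\epsilon_{n'}=0$, and $h_n/h_{n'}\le e^{-\sqrt n/4}$.
Assume $j(n)=1$; the other case is symmetric.
Put $k_1:=n^3$, $k_2:=(n')^3$, $S_j:=\sin(k_jx_j)$, and $C_j:=\cos(k_jx_j)$.
Let $b$ be the matrix whose only nonzero entries are
\[
 b_{12}=b_{21}:=\frac{2\epsilon_n}{k_1k_2f_{n'}}S_1S_2,\qquad
 b_{22}:=\frac{\epsilon_n}{k_2^2f_{n'}}\Big(C_1C_2-2\frac{f_n}{f_{n'}}S_1^2\Big).
\]
Then $b\nabla y=-\epsilon_n(2S_1S_2^2/k_1,\ C_1C_2S_2/k_2,\ 0,\dots,0)$, which has divergence $-\epsilon_nC_1$.
Outside these regions we set $b:=0$. So $a:=a^0+b$ satisfies $\dv(a\nabla y)=0$.

The $n$-th contribution to $b$ is $O(n^Ce^{-\sqrt n/4})$ in the $C^1$-norm.
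The $n$-th contribution to $a^0$ is $O(n^{\beta-1}\log^2n)$ in the $C^{0,\beta}$-norm.
Their supports have bounded overlap.
Hence $a$, extended by $I$ to $t\ge0$, is of class $C^{0,\beta}$ for all $\beta<1$, and $a\ge\frac12I$ if $n_0$ is large.
Since $y$ and $\nabla y$ tend to zero uniformly as $t\nearrow0$, the extension of $y$ by zero is a weak solution.

For $n_0\le s\le n_0+\frac15$, only one mode is present and $b=0$.
On this interval, we cut off $a^0-I$ near $t_0$, and we replace $f_{n_0}$ by a smooth positive function that is constant near $t_0$.
Then $\dv(a\nabla y)=q(t)y$ with bounded $q$. We extend $a$, $q$, and $y$ by even reflection at $t=t_0$.

Let $P_n:=\{x:\cos(n^3x_{j(n)})=1\}$. The function $y$ is positive on the union $\Gamma$ of the sets
\[
 P_n\times\{s=n\},\qquad (P_n\cap P_{n+1})\times\{n\le s\le n+1\},\qquad n\ge n_0 .
\]
This union is connected, as every component of $P_n$ meets every component of $P_{n+1}$.
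From any point with $t\ge t_0$ and $y>0$, we reach $\Gamma$ by moving $x_1$ and $x_2$ so that both cosines increase.
Since $\Gamma$ meets $\{t=t_0\}$, the set $\{y>0\}$ is connected. The same argument applies to $\{y<0\}$.

Finally, there is a diffeomorphism $\Psi$ of $\T^{d-1}\times\R$ onto a tubular neighborhood of a torus embedded in $B$.
We replace $y$ by $y\circ\Psi^{-1}$, extended by zero, and $a$ by $(D\Psi\,a\,D\Psi^T/|\det D\Psi|)\circ\Psi^{-1}$.
Away from the support of $y$, we interpolate smoothly between this matrix and $I$.
\end{proof}

\subsection{Sharpness of the bound}

\begin{theorem}\label{thm_hoelder}
Let $\Omega$ be smooth and $k\ge2$.
There is $a\in\cA$ with $a\in C^{0,\beta}(\overline\Omega)$ for all $\beta<1$ such that \eqref{eq_evp} with $q=0$, $\rho=1$ has a $k$-th eigenfunction with $2(k-1)$ nodal domains.
\end{theorem}
\begin{proof}
We apply Lemma \ref{lem_torus} in $k-1$ disjoint balls and add the solutions.
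The sum $y$ has $\cN(y)=2(k-1)$ and $w(y)\ge k-1$, with equality by \eqref{eq_w}.
The claim follows from Theorem \ref{thm_converse} and Lemma \ref{lem_remove}.
\end{proof}

On the other hand, a failure of unique continuation from one side only does no harm.

\begin{corollary}\label{cor_noucp}
There is a continuous $a\in\cA$ such that Courant's theorem holds for all $q$ and $\rho$, although on a subdomain the equation $Ly=0$ has a nonzero solution that vanishes on an open set.
\end{corollary}
\begin{proof}
In the proof of Lemma \ref{lem_torus}, set $a:=I$ for $t\le t_0$ instead of reflecting.
Near $\{t=0\}$, the function $y$ is a solution as claimed.
Let $\Omega':=\Psi(\T^{d-1}\times(t_0,0))$.
The coefficient is smooth in the domain $\Omega'$, and outside $\Omega'$ it agrees with a smooth element of $\cA$.
Suppose that $v\in\cS(a)$ vanishes on an open subset of $\Omega'$.
By unique continuation for smooth coefficients and bounded potentials \cite{AKS}, $v=0$ in $\Omega'$.
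Then $v$ solves an equation with smooth coefficient in $\Omega$, and $v=0$, which is excluded.
Hence the product of two elements of $\cS(a)$ cannot vanish, and $\ell(a)=1$.
\end{proof}

\section{Bounded measurable coefficients}\label{sec_wada}

Fix $m\ge3$. In view of Theorem \ref{thm_converse}, we look for a solution with $m$ nodal domains whose nodal measures are multiples of one measure.
After translation and scaling, we have $[-1,2]^d\subset\Omega$.
In this section, constants never depend on the generation $n$.

\subsection{A coloring of cubes}

Let $N:=4m+3$ and $r_n:=N^{-n}$. An $n$-cube is a closed cube of the grid $r_n\mathbb Z^d$.
Its $N^d$ children are indexed by $\{0,\dots,N-1\}^d$.
Two $n$-cubes \emph{touch} if they intersect, and they are \emph{adjacent} if they share a face of dimension $d-1$.
A \emph{chain} is a sequence of successively adjacent cubes.
A family of cubes is connected if any two of its members are joined by a chain in the family.

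Every cube will either be \emph{free} or have one of the colors $1,\dots,m$.
The $0$-cube $[0,1]^d$ is free, and all other $0$-cubes have color $1$.
Children of colored cubes inherit the color.
In a free cube $P$, we color the following children for each $i=1,\dots,m$.
\begin{enumerate}
\item[(a)] A child gets color $i$ if at least $d-1$ of its coordinates equal $4i-2$ and none equals $0$ or $N-1$.
\item[(b)] Let $P'$ be adjacent to $P$ across the face $F$. If $P'$ is free or has color $i$, then the child at $F$ whose other $d-1$ coordinates equal $4i-2$ gets color $i$.
\item[(c)] If instead $P'$ has a color $j\ne i$, then the child at $F$ whose other $d-1$ coordinates equal $4i$ gets color $j$.
\end{enumerate}
All remaining children are free.
The cubes from (a) and (b) form the \emph{$i$-cross} of $P$.
A \emph{piece} is a cross or a single cube from (c).
Different pieces of $P$ do not touch. This uses $d\ge3$: two sets of $d-1$ coordinate positions always intersect.
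The purpose of rule (c) is that every free cube has the same number
\[
 K:=N^d-m(d(N-1)+1)\in(N^{d-1},N^d)
\]
of free children.

\begin{lemma}\label{lem_cubes}
Two $n$-cubes of different colors do not touch. For every $R$ there is $R'$ such that the following holds for all $n$.
\begin{enumerate}
\item[(i)] Two free $n$-cubes at distance at most $Rr_n$ are joined by a chain of at most $R'$ free cubes.
\item[(ii)] Let $n\ge1$. Two $n$-cubes of color $i$ at distance at most $Rr_n$, each of which touches a free $n$-cube, are joined by a chain of at most $R'$ cubes of color $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
A colored child of a free cube $P$ meets $\partial P$ at most in the relative interior of one face.
If the neighbor across this face is colored, the child has the same color.
If the neighbor is free, the two layers of children along the face are mirror images of each other.
So the first claim follows by induction.

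(i) We first show that the free children of a free cube are connected.
Indices with at least two odd coordinates are free, and they form a connected family since $d\ge3$.
An index with one odd coordinate is adjacent to this family.
A free index without odd coordinates has a free neighbor in direction $1$ or $2$, because otherwise it would be the center of a cross.
This proves connectedness.
In addition, adjacent free cubes have adjacent free children, namely those whose other coordinates equal $1$.

Next we show by induction that, for every point $z$, the free $n$-cubes containing $z$ are connected.
Suppose that $z$ lies on at least two hyperplanes of the grid of generation $n$.
Then an $(n+1)$-cube containing $z$ is free if and only if its parent is, and the claim carries over to $n+1$.
Otherwise, $z$ lies in one $n$-cube or in two adjacent ones. By the mirror symmetry, it suffices to consider one free parent.
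The indices of its children containing $z$ form a product of sets with at most two elements, and the colored ones belong to one piece.
If this piece is a single cube, the rest of the product is connected.
If it is the $i$-cross, then moving a coordinate away from $4i-2$ within the product keeps an index free.
So all free indices are joined to the one farthest from the center of the cross.

Now choose $l$ with $N^l>R$. The ancestors of generation $\max(n-l,0)$ of the two given cubes touch.
They belong to a connected family of at most $2^d$ free cubes.
The free descendants of this family in generation $n$ are connected, and there are at most $2^dN^{dl}$ of them.

(ii) Let $Q$ be one of the two cubes.
If its parent is free, then $Q$ lies in the $i$-cross of the parent, or it comes from (c) and is joined to that cross through the children of $P'$.
Otherwise, the parent has color $i$ and touches a free $(n-1)$-cube.
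Join these two by a chain of $(n-1)$-cubes with a common point. Its members have color $i$ or are free.
By (b), the $i$-cross of the first free member is attached to its predecessor.
In all cases, $Q$ is joined by a chain of color $i$ and bounded length to the $i$-cross of a free $(n-1)$-cube.
The $i$-crosses of adjacent free cubes are attached to each other, so (ii) follows from (i).
\end{proof}

Let $Z$ be the set of points that lie in a free cube of every generation.
It is compact, and it has measure zero since $K<N^d$.
Let $C_{i,n}$ be the union of the $n$-cubes of color $i$, and $D_i:=\bigcup_n\operatorname{int}C_{i,n}$.
By Lemma \ref{lem_cubes}, $\R^d\setminus Z$ is the disjoint union of the open sets $D_i$.
Every free cube has children of all colors, so $\partial D_i=Z$ for all $i$.

Dividing a unit mass equally among the free children in each generation defines a probability measure $\mu$ on $Z$. It satisfies
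\begin{equation}\label{eq_regular}
 \mu(P)\ge K^{-n}\ \text{ for free $n$-cubes }P,\qquad \mu(B(x,Rr_n))\le C_RK^{-n}.
\end{equation}

\subsection{Exhaustion by smooth sets}

We fix a color $i$ and write $D:=D_i$ and $\delta_n:=\dist_\infty(\cdot,\R^d\setminus C_{i,n})$.
Let $0<\epsilon<1/(4N)$; a further smallness condition, depending only on $d$ and $N$, appears in Lemma \ref{lem_harmonic}.
Let $\eta\in C_c^\infty(-1,1)$ be even and nonnegative with $\int\eta=1$ and $\int_{1/2}^1\eta>0$.
For $n\ge1$, let $\phi_n$ be the convolution of $\chi_{C_{i,n}}$ with $\prod_j(\epsilon r_n)^{-1}\eta(x_j/(\epsilon r_n))$.

Up to translation and scaling, there are only finitely many restrictions of the functions $\phi_n$ to $n$-cubes.
By Sard's theorem, they have a common regular value $\tau$ with $1-(\int_{1/2}^1\eta)^d<\tau<1$. Set
\[
 G_n:=\{\phi_n>\tau\},\qquad\Sigma_n:=\partial G_n,\qquad S_n:=G_{n+1}\setminus\overline{G_n}.
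\]
The $\Sigma_n$ are compact smooth hypersurfaces.
After scaling by $1/r_n$, they have charts and tubular neighborhoods of uniform size, with uniform bounds on all derivatives.
We denote by $\nu$ the unit normal pointing into $G_n$. The choice of $\tau$ gives
\[
 \{\delta_n\ge\epsilon r_n\}\subset G_n\subset\overline{G_n}\subset\{\delta_n>\epsilon r_n/2\}.
\]
Since $\delta_{n+1}\ge\delta_n$, we have $\overline{G_n}\subset G_{n+1}$, $\dist(\Sigma_n,\Sigma_{n+1})\ge cr_n$, and $\bigcup G_n=D$.
As different colors do not touch, every point of $\overline{S_n}$ has $\dist_\infty$ at most $\epsilon r_n$ from a free $n$-cube.

\begin{lemma}\label{lem_paths}
For every $R$ there is $R'$ such that all $x,z\in\Sigma_n$ with $|x-z|\le Rr_n$ are joined by a path in $\Sigma_n$ of length at most $R'r_n$. In particular, $\Sigma_n$ is connected.
\end{lemma}
\begin{proof}
Consider the boxes spanned by the centers of the $2^d$ cubes around a grid point.
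On each of them, $\phi_n$ is monotone along every segment parallel to an axis.
If a box meets $\Sigma_n$, then some of its cubes have color $i$, and the others, of which there is at least one, are free.

Take points $x^\pm$ on the normal at $x$, very close to $x$, with $\phi_n(x^-)<\tau<\phi_n(x^+)$.
Moving one coordinate at a time, we join $x^+$ within $\{\phi_n>\tau\}$ to the center of a cube of color $i$ that touches a free cube.
Likewise, we join $x^-$ within $\{\phi_n<\tau\}$ to the center of a free cube. We do the same for $z\ne x$.
Along the polygons through the centers of the chains from Lemma \ref{lem_cubes}, $\phi_n$ equals $0$ or $1$, respectively.

We obtain a closed curve in a ball $B$ of radius $C_Rr_n$ that meets $\Sigma_n$ only at $x$ and $z$, and there transversally.
The component of $\Sigma_n\cap B$ containing $x$ is a relatively closed hypersurface of $B$.
The curve is contractible in $B$, so it crosses this component an even number of times. Hence the component contains $z$.
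It is covered by a bounded number of charts, which bounds the length of a path.
\end{proof}

For every free $(n-1)$-cube $P$, we single out a flat part of $S_n$.
With $t:=4i-2$, the child $(t+1,t,t,\dots,t)$ of $P$ has color $i$, and the adjacent child $Q'$ with index $(t+1,t+1,t,\dots,t)$ is free.
Let $F$ be their common face. The child of $Q'$ at $F$ whose other coordinates equal $1$ is free. Let $x_P$ be the center of its face in $F$.
In the cube $\{\dist_\infty(\cdot,x_P)<r_{n+1}/2\}$, both $C_{i,n}$ and $C_{i,n+1}$ agree with the same half-space.
Hence, in suitable Euclidean coordinates $(x',x_d)$, the set $S_n$ contains the cylinder
\[
 \{|x'|<r_{n+1}/4,\ 0<x_d<h\},\qquad cr_n\le h\le\epsilon r_n,
\]
with bottom in $\Sigma_{n+1}$, top in $\Sigma_n$, and $\nu=e_d$ on both.
We call its part $U_P:=\{|x'|<h,\ 0<x_d<h\}$ the tube of $P$.

The tubes join $\Sigma_n$ to $\Sigma_{n+1}$, and every component of $S_n$ or $G_1\cap\Omega$ borders on one of these connected surfaces.
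Therefore $D\cap\Omega$ is connected.

\subsection{Construction of the flux}

Let $\theta:=N^{d-2}/K$ and $\gamma_n:=\theta^n/r_n$. Then $\gamma_n\le1$ and $\gamma_nr_n^{d-1}=K^{-n}$.
On $\overline{S_n}$, we define $u$ as the harmonic function with $u=\theta^n$ on $\Sigma_n$ and $u=\theta^{n+1}$ on $\Sigma_{n+1}$.

\begin{lemma}\label{lem_harmonic}
Let $\epsilon$ be small enough. Then $|\nabla u|+r_n|\nabla^2u|\le C\gamma_n$ in $S_n$, $\partial_du\ge c\gamma_n$ in the tubes, and $\partial_\nu u\ge c\gamma_n$ on $\partial S_n$.
\end{lemma}
\begin{proof}
The upper bound follows from Schauder estimates after scaling.
Let $v:=(u-\theta^{n+1})/(\theta^n-\theta^{n+1})\in[0,1]$ and $\varrho:=r_{n+1}/4$.
In the cylinder, comparison with a harmonic polynomial gives
\[
 |v-x_d/h|\le\varrho^{-2}\big(|x'|^2+(d-1)x_d(h-x_d)\big).
\]
The function $v-x_d/h$ vanishes on top and bottom. By odd reflection and interior estimates, its gradient is at most $C_dh/\varrho^2$ in $U_P$.
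Since $h/\varrho\le4N\epsilon$, we get $\partial_dv\ge1/(2h)$ in $U_P$ for small $\epsilon$.

By Lemma \ref{lem_paths}, every $x\in\Sigma_{n+1}$ is joined to the center of the bottom of a tube by a path in $\Sigma_{n+1}$ of length at most $Cr_n$.
Shift this path into $S_n$ along the normals by a small fixed multiple $c'r_n$.
Harnack's inequality along the shifted path gives $v(x-c'r_n\nu)\ge c$, and Hopf's barrier yields $\partial_\nu v(x)\ge c/r_n$.
On $\Sigma_n$, we argue with $1-v$.
\end{proof}

We now modify $\nabla u$ twice. A flow through the tubes adapts the flux to $\mu$ on scales larger than $r_n$.
A flow along the level sets of $u$ then removes the jumps across the surfaces $\Sigma_n$.

In the following, $P$ runs through the free $(n-1)$-cubes.
We call a signed measure \emph{$n$-balanced} if it equals $\sum_P\sigma_P$, where $\sigma_P$ has total mass zero, total variation at most $CK^{-n}$, and support within distance $Cr_n$ of $P$.
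Grouping by parents shows that $(n+1)$-balanced measures are $n$-balanced.

Choose Lipschitz functions $0\le\zeta_P\le1$, supported within distance $Cr_n$ of $P$, with $\zeta_P\ge c$ on $P$, $|\nabla\zeta_P|\le C/r_n$, and $\sum_P\zeta_P=1$ on $\overline{S_n}\cup Z$.
Fix a smooth function $\xi\ge0$ with integral one and compact support in the unit ball of $\R^{d-1}$.
Let $Y_P:=h^{1-d}\xi(x'/h)e_d$ on $\overline{U_P}$ and $Y_P:=0$ on the rest of $\overline{S_n}$. Define on $\overline{S_n}$
\[
 V_n:=\nabla u+\sum_Pt_PY_P,\qquad t_P:=M\int\zeta_P\dd\mu-\int\zeta_P\,\partial_\nu u\dd\cH_{\Sigma_n}.
\]
By \eqref{eq_regular} and Lemma \ref{lem_harmonic}, we can fix $M$, the same for all $n$ and all colors, such that $0\le t_P\le CK^{-n}$.
Then $V_n$ is smooth and divergence-free, with
\begin{equation}\label{eq_V}
 |V_n|+r_n|\nabla V_n|\le C\gamma_n\ \text{ in }S_n,\qquad V_n\cdot\nu\ge c\gamma_n\ \text{ on }\partial S_n .
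\end{equation}
Let $\sigma_n^-:=(V_n\cdot\nu)\cH_{\Sigma_n}$ and $\sigma_n^+:=(V_n\cdot\nu)\cH_{\Sigma_{n+1}}$. The identities
\begin{equation}\label{eq_balanced}
\begin{aligned}
 \sigma_n^--M\mu&=\sum_P\big[(\zeta_P\partial_\nu u+t_PY_P\cdot\nu)\cH_{\Sigma_n}-M\zeta_P\mu\big],\\
 \sigma_n^+-\sigma_n^-&=\dv(\chi_{S_n}V_n)=\sum_P\dv(\zeta_P\chi_{S_n}V_n)
\end{aligned}
\end{equation}
show that both left-hand sides are $n$-balanced.

\begin{lemma}\label{lem_flux}
There are smooth divergence-free fields $J_n$ on $\overline{S_n}$, $n\ge1$, such that $J_1=V_1$, $J_n=V_n$ near $\Sigma_{n+1}$, $J_n\cdot\nu=V_{n-1}\cdot\nu$ on $\Sigma_n$ for $n\ge2$, and
\begin{equation}\label{eq_cone}
 |J_n|^2+|\nabla u|^2\le C\,J_n\cdot\nabla u\quad\text{in }S_n .
\end{equation}
\end{lemma}
\begin{proof}
The field $V_n$ satisfies \eqref{eq_cone}. In the tubes this follows from Lemma \ref{lem_harmonic}, and elsewhere $V_n=\nabla u$.
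Let $n\ge2$ and $f:=(V_{n-1}-V_n)\cdot\nu$ on $\Sigma_n$.
Then $|f|\le C\gamma_n$, and $f\cH_{\Sigma_n}=\sigma_{n-1}^+-\sigma_n^-$ is $(n-1)$-balanced by \eqref{eq_balanced}.
We write it as $\sum\sigma_P$ accordingly. Let $\mathrm{vol}:=\iota_\nu\mathrm dx$ be the area form of $\Sigma_n$.

We first find a smooth $(d-2)$-form $\omega$ on $\Sigma_n$ with
\begin{equation}\label{eq_primitive}
 \mathrm d\omega=f\,\mathrm{vol},\qquad|\omega|\le Cr_n\gamma_n .
\end{equation}
Let $g$ be a smooth function on $\Sigma_n$ with integral zero and support of diameter at most $Rr_n$.
Then $g\,\mathrm{vol}$ has a smooth primitive that is bounded by $C_Rr_n\sup|g|$ and supported within distance $C_Rr_n$ of the support of $g$.
In a single chart, this is the Poincar\'e lemma with compact supports, proved by iterated integration.
The general case follows by splitting $g$ with a partition of unity and moving the integral of each part, chart by chart, along the paths of Lemma \ref{lem_paths} to a common chart.

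Now let $(\psi_j)$ be a smooth partition of unity on $\Sigma_n$ at scale $r_n$, with bounded overlap and $\int\psi_j\dd\cH_{\Sigma_n}\ge cr_n^{d-1}$.
Let $\hat\psi_j$ be the multiple of $\psi_j$ with integral one, and let $\pi:\R^d\to\Sigma_n$ be a Borel nearest point projection. Then
\[
 f=\sum_j\Big(\psi_jf-\hat\psi_j\int\psi_jf\dd\cH_{\Sigma_n}\Big)+\sum_P\Big(\sum_j\hat\psi_j\int\psi_j\circ\pi\dd\sigma_P\Big).
\]
Each term in parentheses is smooth, has integral zero, is bounded by $C\gamma_n$, and has support of diameter at most $Cr_n$.
The supports of their primitives have bounded overlap, and summation gives \eqref{eq_primitive}.

For small $\delta>0$, consider the collar $U:=\{z-s\nu(z):z\in\Sigma_n,\ 0\le s\le\delta r_n\}\subset\overline{S_n}$.
There, $\pi$ is smooth and $\nabla u\cdot(\nu\circ\pi)\ge c\gamma_n$. So $u\le(1-c\delta)\theta^n$ for $s=\delta r_n$.
Let $b:\R\to[0,1]$ be smooth with $b=1$ near $\theta^n$, $b=0$ below $(1-c\delta/2)\theta^n$, and $|b'|\le C/(\delta\theta^n)$.
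Define the field $X$ on $U$ by
\[
 \iota_X\mathrm dx=\mathrm d\big(b(u)\,\pi^*\omega\big)=b(u)\,\pi^*(f\,\mathrm{vol})+b'(u)\,\mathrm du\wedge\pi^*\omega,
\]
and extend it by zero to $\overline{S_n}$. It is smooth and divergence-free.
The first summand corresponds to the field $b(u)(1+O(\delta))\,(f\nu)\circ\pi$, which equals $f\nu$ on $\Sigma_n$.
The second corresponds to a field that is orthogonal to $\nabla u$, vanishes on $\Sigma_n$, and is bounded by $C\gamma_n/\delta$.

Set $J_n:=V_n+X$. It has the required normal traces. For $x\in U$, $z=\pi(x)$, and $b=b(u(x))$, the bounds of Lemma \ref{lem_harmonic} and \eqref{eq_V} give
\[
\begin{split}
 (J_n\cdot\nabla u)(x)&\ge\big[(1-b)V_n(z)+bV_{n-1}(z)\big]\cdot\nu(z)\ \partial_\nu u(z)-C\delta\gamma_n^2\\
 &\ge(c-C\delta)\gamma_n^2,
\end{split}
\]
with constants independent of $\delta$. Fixing $\delta$ small, we obtain \eqref{eq_cone} in $U$.
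\end{proof}

\subsection{Second eigenfunctions with many nodal domains}

\begin{theorem}\label{thm_wada}
Let $\Omega$ be smooth and $m\ge3$.
There is $a\in\cA$ such that \eqref{eq_evp} with $q=0$, $\rho=1$ has a second eigenfunction with exactly $m$ nodal domains.
Its zero set has measure zero and is the boundary in $\Omega$ of each nodal domain.
\end{theorem}
\begin{proof}
For a fixed color, we extend $u$ to $G_1\cap\Omega$ as a positive function that is smooth up to $\Sigma_1$, with $u=\theta$ and $\partial_\nu u=V_1\cdot\nu$ on $\Sigma_1$.
Outside a small neighborhood of $\Sigma_1$, we let it agree with the first Dirichlet eigenfunction of the Laplacian on $\Omega$.
Then $q:=\Delta u/u$ is bounded on $G_1\cap\Omega$.
We set $q:=0$ on $D\setminus G_1$ and $u:=0$ outside $D$.
The functions that equal $u$ on $G_n$ and $\theta^n$ elsewhere converge uniformly to $u$, and their gradients $\chi_{G_n}\nabla u$ are locally bounded uniformly in $n$.
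Near $\partial\Omega$, $u$ is zero or the first eigenfunction. Hence $u\in H^1_0(\Omega)$, $u$ is continuous, and $\{u>0\}=D\cap\Omega$.

Let $J:=\nabla u$ on $G_1\cap\Omega$, $J:=J_n$ on $S_n$, and $J:=0$ elsewhere.
The normal components match on all $\Sigma_n$, so
\[
 \dv(\chi_{G_{n+1}}J)=qu+\sigma_n^+\quad\text{in }\Omega .
\]
Since $\sigma_n^+-M\mu$ is $n$-balanced and there are $K^{n-1}$ free $(n-1)$-cubes, we have
\[
 \Big|\int\varphi\dd(\sigma_n^+-M\mu)\Big|\le Cr_n\|\nabla\varphi\|_{L^\infty}\to0\qquad\forall\varphi\in C_c^\infty(\Omega).
\]
Therefore $\dv J=qu+M\mu$. On $D\cap\Omega$, define
\[
 a:=I-\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}+\frac{J\otimes J}{J\cdot\nabla u}\quad\text{where }\nabla u\ne0,
\]
and $a:=I$ otherwise. By \eqref{eq_cone}, $J$ vanishes where $\nabla u$ does, so $a\nabla u=J$ a.e.
The matrix $a$ is symmetric and positive definite.
It depends continuously on $(\nabla u,J)/|\nabla u|$, which ranges in a compact set by \eqref{eq_cone}.
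So $a$ is bounded and uniformly positive definite.

We do this for all colors. Since the $D_i$ are disjoint and $Z$ has measure zero, we obtain one coefficient $a\in\cA$, one potential $q\in L^\infty(\Omega)$, and functions $u_1,\dots,u_m$ with
\[
 Lu_i-qu_i=M\mu,\qquad\{u_i>0\}=D_i\cap\Omega .
\]
Then $y:=u_1+\dots+u_{m-1}-(m-1)u_m$ belongs to $\cS(a)$ and has the nodal domains $D_i\cap\Omega$.
Its nodal measures are positive multiples of $\mu$, so $w(y)=m-1$.
Theorem \ref{thm_converse} applies with $k=2$, and Lemma \ref{lem_remove} removes the potential.
\end{proof}

\section{Conclusion and outlook}

For $d\ge3$, Courant's bound $k$ for Lipschitz coefficients has to be replaced by the sharp bound $2(k-1)$ for H\"older continuous or continuous coefficients, and for measurable coefficients there is no bound even for $k=2$.
Under Assumption \ref{ass_leb}, the largest excess over Courant's bound for an individual coefficient is $\ell(a)-1$.
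The ellipticity ratio in Theorem \ref{thm_wada} depends on $m$, and we have not determined how fast it must grow.
Our coefficients are matrix-valued, and the sharp H\"older threshold for Courant's theorem with scalar coefficients is not addressed here.

\end{document}
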